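\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\esssup}{ess\,sup}
\let\eps=\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[The optimal rate of statistical stability]{On the optimal rate of statistical stability of Lorenz attractors under $C^1$ perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lorenz flow, singular hyperbolic attractor, statistical stability.}
\subjclass{Primary 37C10, 37C40, 37D45}
\begin{abstract}
A perturbation of $C^1$ size $\eps$ moves the physical measure of the Lorenz attractor, or of any singular hyperbolic attractor of a $C^2$ flow in $\R^3$, by $O(\sqrt\eps)$ in the Wasserstein distance. We prove this bound and show that it is attained for every such attractor.
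\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The equations
\begin{equation}\label{LS}
\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z
\end{equation}
were proposed by Lorenz \cite{Lo} in a study of convection. Their individual solutions cannot be predicted for long, so one studies time averages instead. Geometric models for \eqref{LS} were built in \cite{ABS,GW}. They belong to the class of singular hyperbolic attractors \cite{MPP}, and by the work of Tucker \cite{Tu} so does the attractor of \eqref{LS} itself. Such an attractor carries a unique physical measure \cite{APPV}, and H\"older observables satisfy the central limit theorem and its functional version \cite{HM,BM,AM2}. Statistical stability, that is, continuous dependence of the physical measure on the vector field, was proved by Alves and Soufi \cite{AS} for geometric Lorenz flows with a $C^2$ stable foliation, and by Bahsoun and Ruziboev \cite{BR} for families with a $C^{1+\alpha}$ stable foliation. Continuity of the variance was obtained in \cite{BMR}. The most general result is due to Ara\'ujo \cite{A1}, who proved statistical stability of sectional hyperbolic attracting sets when vector fields with H\"older derivative converge in the $C^1$ topology; see also \cite{A2,FS}. These theorems give no rate. Rates are known for some Lorenz-like maps under uniform regularity assumptions \cite{GL,BG}.

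\bigskip

In this paper we find the optimal rate for the flow in the $C^1$ topology, which is the topology used in \cite{BR,A1}. Nothing is assumed about the perturbed vector field except that it is $\eps$-close in $C^1$ to the unperturbed one. Let $\varphi$ be a Lipschitz observable whose variance $\sigma(\varphi)^2$ in the central limit theorem is positive. We prove that, for small $\eps$, the largest possible change in the time average of $\varphi$ lies between
$$c\,\sigma(\varphi)\sqrt\eps\qquad\text{and}\qquad C\,\sigma(\varphi)\sqrt\eps,$$
where $c,C>0$ do not depend on $\varphi$. The lower bound is realised by $C^\infty$ perturbations. For $\alpha$-H\"older observables the optimal exponent is $\min\{\alpha,1/2\}$. The reason for the square root is that such a perturbation distorts probabilities by a bounded factor up to time $1/\eps$, and averages over that time fluctuate by $\sigma(\varphi)\sqrt\eps$. A related square root appears in the inequalities of Kadyrov \cite{Ka} and R\"uhr and Sarig \cite{RS} for measures of almost maximal pressure on a fixed Markov shift; the sharp constant in \cite{RS} is also proportional to $\sigma(\varphi)$. We borrow from Liao the idea of measuring distances relative to the speed of the flow (see \cite{GY}), and from the method of standard pairs (see \cite{CD}) the use of unstable curves and a growth lemma. Changing the probability of a set of orbits by modifying the derivative on small scales goes back to Bowen \cite{Bo}.

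\bigskip

Section \ref{setup} contains the assumptions, the known results that we use, and the main result (Theorem \ref{main}). Section \ref{pf} contains the proofs. There we first establish estimates that hold for all perturbations, and then deduce the upper and the lower bound.

\section{Setup and statement of main result}\label{setup}
\subsection{A singular hyperbolic attractor}
Let $X_0$ be a $C^2$ vector field on $\R^3$. Only a bounded region matters, so we may assume that $X_0$ has compact support. The flow of a vector field $X$ is denoted by $X^t$, and $m(A)=\|A^{-1}\|^{-1}$. We assume that $X_0$ has a compact invariant set $\Lambda$ with the following properties.
\begin{itemize}
\item $\Lambda=\bigcap_{t\ge0}X_0^t(U)$ for a bounded open set $U$ with smooth boundary, along which $X_0$ points strictly inwards. We call such a set a trapping region.
\item $\Lambda$ is the $\omega$-limit set of one of its regular points. It contains at least one equilibrium, and all its equilibria are hyperbolic.
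\item There are $C,c>0$ and a continuous invariant splitting $E^s\oplus E^{cu}$ over $\Lambda$, with $\dim E^{cu}=2$, such that for $t\ge0$
$$\|DX_0^t|E^s\|\le Ce^{-ct}\min\{1,m(DX_0^t|E^{cu})\},\quad |\det (DX_0^t|E^{cu})|\ge C^{-1}e^{ct}.$$
\end{itemize}
This includes \eqref{LS} and the geometric Lorenz attractors. Recall that $X_0\in E^{cu}$ on $\Lambda$, and that $\Lambda$ has arbitrarily small trapping regions.

\subsection{Known properties of the unperturbed flow}\label{known}
For $0<\alpha\le1$ let $\mathcal C^\alpha$ be the space of bounded $\alpha$-H\"older functions on $\R^3$, with norm $\|\cdot\|_\alpha$. Thus $\alpha=1$ means Lipschitz. We write
$$S_t\varphi=\int_0^t\varphi\circ X^s\,ds,\qquad S^0_t\varphi=\int_0^t\varphi\circ X_0^s\,ds.$$
\begin{enumerate}
\item[a)] There is an ergodic invariant probability measure $\mu$ with support $\Lambda$ whose basin contains Lebesgue almost every point of $U$. It has one positive Lyapunov exponent, and its conditional measures on unstable manifolds have positive densities (\cite[Theorems B and C]{APPV} and \cite{LY}).
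\item[b)] $\Lambda$ has zero volume \cite{AAPP} and contains no arc of a strong stable manifold \cite[Section 2.3]{APPV}.
\item[c)] Near $\Lambda$ the bundle $E^s$ extends to an invariant H\"older line field, tangent to an invariant foliation by exponentially contracted curves \cite{AM1}. Consider a small cross-section on which $X_0\notin E^s$. Projecting these curves along the flow gives a foliation of the section whose holonomies are uniformly $C^{1+\theta}$, for some $\theta>0$ \cite[Section 6 and Lemma 7.1]{AM2}.
\item[d)] For $\varphi\in\mathcal C^\alpha$ there is $\sigma(\varphi)\ge0$ such that, under $\mu$, the process
$$B_n(u)=n^{-1/2}\big(S^0_{nu}\varphi-nu\,\mu(\varphi)\big)$$
converges in law in $C[0,L]$, for every $L$, to $\sigma(\varphi)B$. Here $B$ is a standard Brownian motion. Moreover $\sigma(\varphi)>0$ outside a closed subspace of infinite codimension (\cite[Section 1.1]{BM} and \cite[Section 9]{AM2}).
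\end{enumerate}
In c), let $\xi$ be the projection of the section along the leaves onto a transversal. It is Lipschitz, and uniformly $C^{1+\theta}$ along parallel transversals. By interpolation its transversal derivative is jointly H\"older. Since it is constant along a H\"older line field, $\xi$ is a $C^{1+\theta}$ submersion, after decreasing $\theta$. We also take $E^s$ to be $\theta$-H\"older.

\subsection{Perturbations}
We allow every $C^1$ vector field $X$ with $\|X-X_0\|_{C^1}\le\eps$. Such a field is not assumed to have a physical measure, so we work with time averages and define
$$\Delta(\varphi,\eps)=\sup_{\|X-X_0\|_{C^1}\le\eps}\ \esssup_{x\in U}\ \limsup_{t\to\infty}\Big|\frac1tS_t\varphi(x)-\mu(\varphi)\Big|.$$
The essential supremum refers to Lebesgue measure. If $\mu_X$ is a physical measure of $X$ supported in $U$, then $|\mu_X(\varphi)-\mu(\varphi)|\le\Delta(\varphi,\eps)$. Such measures exist when $X$ is $C^2$ and $\eps$ is small \cite[Theorem A]{A1}.

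\subsection{Statement of the main results}
\begin{theorem}\label{main}
There are $\eps_0,c,C>0$, depending only on $X_0$ and $U$, such that the following holds for every $\alpha\in(0,1]$.
\begin{enumerate}
\item[1)] There is $C_\alpha$ such that for all $\varphi\in\mathcal C^\alpha$ and $\eps\le\eps_0$,
$$\Delta(\varphi,\eps)\le C_\alpha\|\varphi\|_\alpha\,\eps^{\min\{\alpha,1/2\}}.$$
\item[2)] If $\alpha>1/2$ and $\varphi\in\mathcal C^\alpha$, then $\limsup_{\eps\to0}\eps^{-1/2}\Delta(\varphi,\eps)\le C\sigma(\varphi)$.
\item[3)] If $\varphi\in\mathcal C^\alpha$ and $\sigma(\varphi)>0$, then for every small enough $\eps$ there is a $C^\infty$ vector field $Y$ with $\|Y\|_{C^1}\le\eps$ such that, for the flow of $X_0+Y$ and almost every $x\in U$,
$$\liminf_{t\to\infty}\frac1tS_t\varphi(x)\ge\mu(\varphi)+c\,\sigma(\varphi)\sqrt\eps.$$
\item[4)] The exponent in 1) cannot be increased.
\end{enumerate}
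\end{theorem}
Let $W_1$ denote the Wasserstein distance. The case $\alpha=1$ gives the following.
\begin{corollary}
There are $c,C>0$ such that, for small $\eps$,
$$c\sqrt\eps\le\sup W_1(\mu_X,\mu)\le C\sqrt\eps.$$
The supremum is over all $C^1$ fields $X$ with $\|X-X_0\|_{C^1}\le\eps$ and all their physical measures $\mu_X$ in $U$. The same holds if $X-X_0$ is required to be $C^\infty$.
\end{corollary}
\begin{remark}
In \cite{BR} each perturbed flow is required to have a $C^{1+\alpha}$ stable foliation, and the quotient maps $T_\eps$ must satisfy several uniform conditions, including a bound on the $p$-variation of $1/T_\eps'$. The conclusion is weak$^*$ convergence of the physical measures. For $X_0$ as above this follows from 1), with none of these conditions, because Lipschitz functions are dense in $C(\overline U)$. The perturbations in 3) are small only in $C^1$. We do not claim that the exponent $1/2$ is optimal within families that are bounded in a stronger norm.
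\end{remark}

\section{Proofs}\label{pf}
The letters $C,c$ denote positive constants depending only on $X_0$ and $U$, and subscripts indicate any further dependence. We write $A\asymp A'$ if $cA\le A'\le CA$. Throughout, $\eps$ is small. We may replace $U$ by any smaller trapping region, since for small $\eps$ all orbits from $U$ enter it.

\subsection{Estimates that hold for all perturbations}
\subsubsection{Linear estimates}
Extend $E^{cu}$ continuously to a neighbourhood of $\Lambda$. After multiplying $X_0$ by a large constant, the usual cone argument (see \cite[Proposition 3.1]{AM1}) gives $C,\lambda>0$ with the following property. For every small $a>0$ there are a trapping region $U_0$ and $\delta_*>0$ for which the next paragraph holds.

Let $x_t$, $0\le t\le T$, be an orbit in $U_0$ of a field $\delta_*$-close to $X_0$. Let $\Phi(t,s)$ be the fundamental solution of $\dot v=A_tv$, where $\|A_t-DX_0(x_t)\|\le\delta_*$. Let $P$ be a plane within angle $4a$ of $E^{cu}_{x_0}$. Then $P_t=\Phi(t,0)P$ and $L_t=\Phi(t,T)E^s_{x_T}$ are within angle $Ca$ of $E^{cu}$ and $E^s$ respectively, and $P_t$ is within angle $a/2$ of $E^{cu}$ for $t\ge1/4$. Moreover, for $s\le t$,
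\begin{equation}\label{cones}
\begin{aligned}
\|\Phi(t,s)|L_s\|&\le Ce^{-2\lambda(t-s)}\,m(\Phi(t,s)|P_s),\\
|\det(\Phi(t,s)|P_s)|&\ge C^{-1}e^{2\lambda(t-s)}.
\end{aligned}
\end{equation}
The perturbations are harmless here because the cone conditions are checked on a time interval of fixed length. We fix a small $a$ and assume $\overline U\subset U_0$.

\begin{lemma}\label{cocycle}
If $(A_t,P)$ and $(A'_t,P')$ are as above, along the same orbit, then
$$\Big|\log\frac{|\det(\Phi'(T,0)|P')|}{|\det(\Phi(T,0)|P)|}\Big|\le C+C\int_0^T\|A_t'-A_t\|\,dt.$$
\end{lemma}
\begin{proof}
Up to a bounded factor, areas at time $T$ may be measured by a $2$-form $\Omega$ with kernel $E^s_{x_T}$. The pull-back of $\Omega$ to time $t$ has kernel $L_t$. As $L_0$ is uniformly transverse to both $P$ and $P'$, changing the plane costs a bounded factor. Now let $P=P'$ have basis $v_1,v_2$, and use the matrices $A_t+u(A_t'-A_t)$, $0\le u\le1$. Variation of constants gives
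$$\partial_u\log|\Omega(\Phi(T,0)v_1,\Phi(T,0)v_2)|=\int_0^T\operatorname{tr}\big(\Pi_t(A_t'-A_t)\big)\,dt,$$
where $\Pi_t$ is the projection onto $P_t$ along $L_t$. These projections are uniformly bounded.
\end{proof}

\subsubsection{Unstable curves and cells}
Put $r=|X_0|$. On $U_0$ this function is comparable with the distance to the set of equilibria. Let
$$\mathcal X_\eps=\{X:\ \|X-X_0\|_{C^1}\le\eps,\ |X-X_0|\le\eps r\text{ on }U_0\}.$$
The general case will be reduced to this one by a change of coordinates. For $X\in\mathcal X_\eps$ we write $x_t=X^tx$ and $r_t=r(x_t)$. We shall often use that $|\frac d{dt}\log r_t|\le C$. We fix constants $\delta_0\gg\delta_1\gg\delta_2>0$, each small enough in terms of all earlier choices.

A \emph{$u$-curve} is a compact $C^1$ arc $W\subset U$ with the following two properties.
\begin{itemize}
\item Its length satisfies $0<|W|\le\delta_0r_W$, where $r_W=\min_Wr$.
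\item At each $x\in W$, the line $T_xW$ is within angle $a$ of $X_0(x)^\perp$, and the plane $T_xW\oplus\R X_0(x)$ is within angle $a$ of $E^{cu}_x$.
\end{itemize}
The \emph{size} of $W$ is $\|W\|=|W|r_W\le\min\{1,r_W^2\}$. Normalised length on $W$ is denoted by $\PP_W$, and its expectation by $\E_W$. For $x\in W$ let $J_t(x)$ be the factor by which $DX^t$ expands area in $T_xW\oplus\R X(x)$.

Let $I\subset W$ be an arc and $x\in I$. We slide $I$ along the flow to the planes $N_t=x_t+X_0(x_t)^\perp$. That is, for $y\in I$ we let $\tau_y(t)$ be the continuous solution of $X^{\tau}y\in N_t$ with $\tau_y(0)$ near $0$, and we put
$$I^t=\{X^{\tau_y(t)}y:y\in I\},\qquad \ell_t=|I^t|/r_t.$$
By the implicit function theorem this can be continued as long as $\ell_t\le\delta_0$. It also makes sense for small negative $t$. We say that $I$ is \emph{narrow} up to time $t$ if $\ell_s\le\delta_0/4$ on $[0,t]$. In that case the tangents of $I^s$ differ by an angle at most $Ca$, so $I^s$ is almost straight, and $I^s$ is a $u$-curve for $1\le s\le t$. Differentiating $\langle X^{\tau_y(s)}y-x_s,X_0(x_s)\rangle=0$ in $s$, and comparing areas, we get
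\begin{equation}\label{slide}
|\tau_y(0)|\le C\ell_0,\qquad|\tau_y'(s)-1|\le C\ell_s,\qquad |I^s|\,r_s\asymp r_W\int_IJ_{\tau_y(s)}(y)\,dy.
\end{equation}
The last relation also holds for the image of every subarc of $I$. Since $\tau_y'\ge1/2$, it follows from \eqref{cones} that
\begin{equation}\label{back}
\ell_s\le Ce^{-\lambda(t-s)}r_s^{-2}\,|I^t|\,r_t\qquad(0\le s\le t).
\end{equation}
A \emph{cell of depth $t$ at $x$} is an arc that is narrow up to time $t$ and satisfies $\int_0^t\ell_s\,ds\le1$.

\begin{lemma}\label{cells}
Let $X\in\mathcal X_\eps$, let $W$ be a $u$-curve and let $x\in W$.
\begin{enumerate}
\item[i)] Let $y$ lie in a cell of depth $t$ at $x$, let $s\le t$ and $f\in\mathcal C^\beta$. Then $|\tau_y(s)-s|\le C$, $r(y_s)\asymp r(x_s)$, and
$$|S_sf(y)-S_sf(x)|\le C_\beta\|f\|_\beta,\qquad \Big|\log\frac{J_t(y)}{J_t(x)}\Big|\le C(1+\eps t).$$
\item[ii)] Let $t\ge1$, $\zeta>0$ and $\zeta\int_0^te^{-\lambda(t-s)}r_s^{-2}ds\le\delta_1$. Then some cell $I$ of depth $t$ at $x$ is a neighbourhood of $x$ in $W$ and satisfies
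$$\min\{\zeta,\,ce^{\lambda t}\|W\|\}\le|I^t|\,r_t\le\zeta.$$
\end{enumerate}
\end{lemma}
\begin{proof}
i) The first two claims follow from \eqref{slide}. By \eqref{back},
$$|I^s|\le(\ell_sr_s^2)^{1/2}\le Ce^{-\lambda(t-s)/2}.$$
This gives the third claim, after the substitution $\tau_y$ in the integral along the orbit of $y$. For the last claim apply Lemma \ref{cocycle} to $A_s=DX(x_s)$ and $A'_s=\tau_y'(s)DX(y_{\tau_y(s)})$. As $DX_0$ is Lipschitz, $\|A_s'-A_s\|\le C(\ell_s+\eps)$.

ii) Let $I$ be a ball around $x$ in $W$, and increase its radius from $0$. As long as $I$ is narrow and $|I^t|r_t\le\zeta$, \eqref{back} bounds $\ell_s$ by $C\zeta e^{-\lambda(t-s)}r_s^{-2}$. This function has integral at most $C\delta_1$ and bounded logarithmic derivative, so its maximum is at most $C\delta_1<\delta_0/4$. Hence $I$ remains a cell until $|I^t|r_t=\zeta$ or $I=W$. In the second case use \eqref{back} with $s=0$.
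\end{proof}

For $x\in W$ define
$$Q_t(x)=\frac{e^{-\lambda t}}{\|W\|}+\int_0^te^{-\lambda(t-s)}r_s^{-2}\,ds.$$
The cell given by ii) with $\zeta=\delta_1/Q_t(x)$ is called \emph{standard}. It satisfies
\begin{equation}\label{standard}
\|I^t\|^{-1}\asymp Q_t(x)\asymp Q_t(y)\qquad(y\in I).
\end{equation}
If a standard cell is chosen at each point of a compact subset of $W$, then finitely many of them cover this subset, with no point of $W$ in more than two. All covers below are of this kind.

We say that $X$ has \emph{distortion at most $D$ up to time $T$} if $\max_IJ_t\le D\min_IJ_t$ for every cell $I$ of depth $t\le T$ in every $u$-curve. By \eqref{slide}, the sliding map $I\to I^t$ then preserves normalised length up to a factor $CD$. By Lemma \ref{cells} one can always take $D=e^{C(1+\eps T)}$.

\subsubsection{A growth lemma}
The next estimate controls the passages near the equilibria.
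\begin{lemma}\label{growth}
There is $\gamma\in(0,\lambda)$ with the following property. If $X\in\mathcal X_\eps$ has distortion at most $D$ up to time $T$, then for every $u$-curve $W$ and $t\le T$,
$$\E_W r_t^{-2}+\E_WQ_t\le C_D\Big(1+\frac{e^{-\gamma t}}{\|W\|}\Big).$$
\end{lemma}
\begin{proof}
We first treat a single passage. Fix a small $b>0$, and for $s,u\ge0$ let
$$E=\{x\in W:\ \max_{0\le s'\le s}r_{s'}\le b,\ r_s\le u\}.$$
Suppose $E\ne\emptyset$, so that $W$ is near an equilibrium $o$. The map $(x,t)\mapsto X^tx$ embeds $W\times[0,\delta_0]$ as an almost flat surface, whose chords are within angle $Ca$ of $E^{cu}_o$. The image $Z$ of $E\times[0,\delta_0]$ has area comparable with $|E|r_W$. Up to time $s$, the difference of two orbits starting in $Z$ solves a linear equation whose matrix is $O(b+\eps)$-close to $DX_0(o)$. By domination at $o$, this difference is never parallel to $E^s_o$. So the projection along $E^s_o$ is injective on $X^s(Z)$. This set lies within distance $Cu$ of $o$, and its tangent planes are close to $E^{cu}_o$. Its area is therefore at most $Cu^2$, and \eqref{cones} gives
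$$\PP_W(E)\le Cu^2e^{-2\lambda s}/\|W\|.$$
Also $u\ge r_We^{-Cs}$, so $e^{-\lambda s}\le(u/r_W)^d$ for a constant $d>0$. Thus
$$\PP_W(E)\le Cu^{2+d}e^{-\lambda s}\|W\|^{-1}r_W^{-d}.$$
Integrating this tail bound we obtain, with $\vartheta=2/(2+d)<1$,
\begin{equation}\label{passage}
\E_W\big[r_s^{-2};\ \max_{s'\le s}r_{s'}\le b\big]\le C\big(e^{-\lambda s}\|W\|^{-1}r_W^{-d}\big)^\vartheta.
\end{equation}

Now fix $t\le T$ and constants $b\gg b'\gg b''>0$. Let $E_0$ be the set of $x\in W$ with $r_s\le b'$ on $[0,t]$. For integers $1\le j\le t$, let $E_j$ be the set where $r_s\le b'$ on $[j,t]$ and $r_j\ge b''$. These compact sets cover $\{r_t\le b''\}$. Since $r_W^2\ge\|W\|$, \eqref{passage} gives
$$\E_W[r_t^{-2};E_0]\le Ce^{-\vartheta\lambda t}/\|W\|.$$
For $j\ge1$, cover $E_j$ by standard cells $I$ of depth $j$ and apply \eqref{passage} to each $I^j$, with $s=t-j$. We have $r\ge c$ on $I^j$, and the bounded time shifts $\tau_y(j)-j$ change $r$ by bounded factors. By \eqref{standard} and Jensen's inequality,
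$$\E_W[r_t^{-2};E_j]\le C_De^{-\vartheta\lambda(t-j)}(\E_WQ_j)^\vartheta.$$

Put $\gamma=\vartheta\lambda/2$, $w_t=1+e^{-\gamma t}/\|W\|$ and $A=\sup_{t\le T}w_t^{-1}\E_Wr_t^{-2}$, which is finite. The definition of $Q_t$ gives $\E_WQ_t\le C(1+A)w_t$. Summing the estimates above over $j$, we find $A\le C_D(1+A)^\vartheta$. Since $\vartheta<1$, this bounds $A$ in terms of $D$.
\end{proof}

\subsubsection{From a finite time estimate to time averages}
\begin{proposition}\label{renewal}
For every $D$ there are $p,\rho>0$ with the following property. Let $\|f\|_\alpha\le M$, let $T\ge T_0(D,\alpha,M)$, and let $H\ge T^{1/4}$. Suppose that $X\in\mathcal X_\eps$ has distortion at most $D$ up to time $2T$, and that
\begin{equation}\label{block}
\PP_W\Big(\max_{t\le T}S_tf\le H,\ \ S_Tf\le-10H\Big)\ge1-p
\end{equation}
for every $u$-curve with $\|W\|\ge\rho$. Then $\limsup_{t\to\infty}t^{-1}S_tf\le0$ almost everywhere in $U$.
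\end{proposition}
\begin{proof}
Dividing $f$ and $H$ by $M$, we may assume $\|f\|_\alpha\le1$. Then $H\le T/10$ by \eqref{block}, and $H/\log T$ is as large as we wish.

Let $W$ be any $u$-curve. For $x\in W$ let $n(x)$ be the first integer $n\le2T$ with $|S_nf(x)|\ge4H$, or $\lfloor2T\rfloor$ if there is none. Note that $n(x)\ge4H$. Call $x$ \emph{bad} if $S_{n(x)}f(x)>-4H$. Cover $W$ by standard cells $I_i$ at points $x_i$, of depth $n_i=n(x_i)$. Put
$$W_i=I_i^{n_i},\qquad p_i=|I_i|/|W|,\qquad s_i=\max_{y\in I_i}S_{\tau_y(n_i)}f(y).$$
By Lemma \ref{cells}, $s_i\le6H$, and $s_i\le-3H$ unless $x_i$ is bad. Let $D_1=CD$ bound the distortion of the sliding maps. We claim that, for suitable constants $b,A$ depending on $D$, and with $q=A/H$,
\begin{equation}\label{drift}
\Sigma:=\sum_ip_i\,e^{bs_i/H}\|W_i\|^{-q}\le\frac1{2D_1}\|W\|^{-q}.
\end{equation}

Let $Q^*$ be the maximum of $Q_n$ over the integers $n\in[4H,2T]$. Lemma \ref{growth} gives $\E_WQ^*\le C_DT\max\{1,e^{-4\gamma H}/\|W\|\}$. For large $T$ we have $2q\le1$ and $(C_DT)^{2q}\le2$. So \eqref{standard} and Jensen's inequality give
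\begin{equation}\label{sizes}
\sum_ip_i\|W_i\|^{-2q}\le4\max\{1,e^{-4\gamma H}/\|W\|\}^{2q}.
\end{equation}
If $\|W\|<e^{-\gamma H}$, the Cauchy--Schwarz inequality now yields
\begin{equation}\label{short}
\Sigma\le3e^{6b-\gamma A}\|W\|^{-q}.
\end{equation}

Suppose instead that $\|W\|\ge e^{-\gamma H}$. Then $\E_WQ_H\le C_D$. Cover $\{Q_H\le c/\rho\}$ by standard cells of depth $H$. Their images have size at least $\rho$, so \eqref{block} applies to them. Hence every $y$ outside a set of probability $C_D(\rho+p)$ has a time $T'=T+H+O(1)$ such that
$$S_tf(y)\le3H\ \text{ for }t\le T',\qquad S_{T'}f(y)\le-8H.$$
Such a point cannot lie in a cell $I_i$ with $x_i$ bad. Indeed, if $n_i\le T'$ then $S_{n_i}f(x_i)\ge4H$, and if $n_i>T'$ then $|S_{T'}f(x_i)|\le5H$. Both contradict Lemma \ref{cells}. So the $p_i$ with $x_i$ bad have sum at most $C_D(\rho+p)$. By \eqref{sizes} and Cauchy--Schwarz,
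\begin{equation}\label{long}
\Sigma\le2\big(2e^{-6b}+C_De^{12b}(\rho+p)\big)^{1/2}.
\end{equation}
Choose $b$ large, then $A$ large and $p,\rho$ small. As $\|W\|\le1$, \eqref{short} and \eqref{long} imply \eqref{drift}.

Repeat the construction on each $W_i$, and continue in this way. Pulling back to $W$ gives covers of $W$ by arcs of generations $k=1,2,\dots$. A point $y$ of an arc of generation $k$ reaches the corresponding $u$-curve at a time $t_k(y)$, and $1\le t_{k+1}-t_k\le3T$ along nested arcs. By \eqref{drift} and induction,
$$\sum_{I\text{ of generation }k}\frac{|I|}{|W|}\exp\Big(\frac bH\max_IS_{t_k}f\Big)\le2^{-k}\|W\|^{-q}.$$
By the Borel--Cantelli lemma, almost every $y\in W$ has $S_{t_k}f(y)\le0$ for all large $k$. So the conclusion holds almost everywhere on every $u$-curve.

The equilibria are saddles, so their stable manifolds have zero volume. Every other orbit in $U$ is outside a fixed neighbourhood of the equilibria at arbitrarily late times. For small $\eps$ it is then so close to $\Lambda$ that $X_0$ is within angle $a/2$ of $E^{cu}$. A neighbourhood of such a point is a union of parallel segments that are $u$-curves. The set where the conclusion fails is invariant, so it has zero volume by Fubini's theorem.
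\end{proof}

\subsubsection{Comparing two flows}
Let $X,\tilde X\in\mathcal X_\eps$ satisfy $|X-\tilde X|\le\kappa r$ on $U_0$, where $\kappa\le2\eps$. Quantities defined with $\tilde X$ carry a tilde. Let $W$ be a $u$-curve with $\|W\|\ge\rho$, let $T\ge2$ and $0<\zeta\le\rho$. For $x\in W$ put
$$e_x(t)=\big(C_1\kappa+\zeta e^{-\lambda(T-t)}\big)r_t^{-2},$$
where $C_1$ is a large constant and $r_t$ refers to the $X$-orbit of $x$. We call $x$ \emph{good} if $\int_0^Te_x\le\delta_2$ and the distance from $x$ to the ends of $W$ is at least $\zeta|W|$. Then $\max e_x\le C\delta_2$. If $X$ has distortion at most $D$ up to time $T$, Lemma \ref{growth} gives
\begin{equation}\label{notgood}
\PP_W(x\text{ is not good})\le C_{D,\rho}(\kappa T+\zeta).
\end{equation}

We say that $y\in W$ \emph{shadows} a good point $x$ if there is a $C^1$ function $\tau$ on $[0,T]$ with
$$|\tau(0)|<e_x(0),\qquad r_t^{-1}|\tilde X^{\tau(t)}y-x_t|+|\tau'(t)-1|<e_x(t)\quad(0\le t\le T).$$
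These are open conditions, so the relation is measurable. They imply $|\tau(t)-t|\le C$ and
$$|\tilde X^{\tau(t)}y-x_t|\le C\kappa/r_t+Ce^{-\lambda(T-t)/2}.$$
Arguing as in Lemma \ref{cells} we obtain, for $t\le T$ and $f\in\mathcal C^\beta$,
\begin{align}
|\tilde S_tf(y)-S_tf(x)|&\le C_\beta\|f\|_\beta\Big(1+\kappa^\beta\int_0^Tr_s^{-2}ds\Big),\label{shsum}\\
|\log\tilde J_T(y)-\log J_T(x)|&\le C(1+\eps T).\label{shjac}
\end{align}

\begin{proposition}\label{compare}
Assume $\kappa\le c\zeta\rho$. Let $F,\tilde F\ge0$ be measurable functions on $W$ such that
$$F(x)\tilde J_T(y)\le\tilde F(y)J_T(x)$$
whenever $x$ is good and $y$ shadows $x$. Then $\E_W[F;\text{\rm good}]\le C\zeta^{-1}\E_W\tilde F$.
\end{proposition}
\begin{proof}
\emph{Step 1: a good point $x$ has a shadow.} We look for $v_t\perp X_0(x_t)$ and $h_t\in\R$ such that $z_t=x_t+v_t$ solves $\dot z=(1+h)\tilde X(z)$. This equation reads
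\begin{equation}\label{lin}
\dot v=DX(x_t)v+hX(x_t)+q,
\end{equation}
where
\begin{equation}\label{nonlin}
q=(1+h)\big(\tilde X(x_t+v)-X(x_t)\big)-DX(x_t)v.
\end{equation}

We first solve \eqref{lin} for a given continuous $q$. Use \eqref{cones} with $A_t=DX(x_t)$ and $P=T_xW\oplus\R X(x)$. Let $\pi_t$ be the projection onto $X_0(x_t)^\perp$ along $X(x_t)$. The cocycle $\Psi(t,s)=\pi_t\Phi(t,s)$ on these normal planes preserves the uniformly transverse lines $\pi_tP_t$ and $\pi_tL_t$. For $s\le t$ let $a^u(s,t)$ and $a^s(s,t)$ be its norms on these two lines, each multiplied by $r_s/r_t$. Since $X(x_s)\in P_s$, we have
$$a^u(s,t)\asymp|\det(\Phi(t,s)|P_s)|\,\frac{r_s^2}{r_t^2},\qquad m(\Phi(t,s)|P_s)\frac{r_s}{r_t}\le C\min\{1,a^u(s,t)\}.$$
Hence $a^s(s,t)\le Ce^{-2\lambda(t-s)}\min\{1,a^u(s,t)\}$. Define the weight
$$R_t=\max_{t\le t'\le T}e^{\lambda(t'-t)}/a^u(t,t').$$
Then $1\le R_t\le Cr_t^{-2}$, and for $s\le t$,
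\begin{equation}\label{weight}
\frac{R_t}{a^u(s,t)}\le e^{-\lambda(t-s)}R_s,\qquad a^s(s,t)R_s\le Ce^{-\lambda(t-s)}R_t.
\end{equation}
The first inequality follows from the cocycle property. For the second, let $t'$ realise the maximum in $R_s$. If $t'\le t$, use $a^s(s,t)=a^s(s,t')a^s(t',t)$. If $t'\ge t$, use $a^u(s,t')=a^u(s,t)a^u(t,t')$.

Slide $W$ to $N_0$ along $\tilde X$. With $x$ as origin, the result is the graph of a $1$-Lipschitz map $\Gamma$ from an interval of $\pi_0P_0$ to $\pi_0L_0$, with $\Gamma(0)=0$. Extend $\Gamma$ to the whole line with the same Lipschitz constant. Split $\pi_tq_t=q^u_t+q^s_t$ along the two lines, and let $v=v^u+v^s$, where
$$v^u_t=-\int_t^T\Psi(t,t')q^u_{t'}\,dt',\qquad v^s_t=\Psi(t,0)\Gamma(v_0^u)+\int_0^t\Psi(t,t')q^s_{t'}\,dt'.$$
Then $v$ solves \eqref{lin} for a unique $h$. Differentiating $\langle v_t,X_0(x_t)\rangle=0$ shows that $h_t$ is linear in $(v_t,q_t)$, with $|h_t|\le C(|v_t|+|q_t|)/r_t$. By \eqref{weight}, the map $q\mapsto(v,h)$ fixes $0$ and is $C$-Lipschitz for the norms
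$$\max_t\frac{|q_t|}{r_tR_t}\qquad\text{and}\qquad\max_t\frac{|v_t|/r_t+|h_t|}{R_t}.$$

Now consider \eqref{nonlin}. At $(v,h)=0$ we have $|q|\le\kappa r_t$. On a ball of radius $C\kappa$ in the second norm we have $|v|/r_t+|h|\le C\delta_2$, because $x$ is good. Recall that $DX_0$ is Lipschitz and that $DX$ and $D\tilde X$ are $\eps$-close to it. So on this ball $q/r_t$ is a Lipschitz function of $(v/r_t,h)$, with constant $C(\delta_2+\eps)$. The contraction principle gives a solution of \eqref{lin} and \eqref{nonlin} with
$$|v_t|/r_t+|h_t|\le C\kappa r_t^{-2}.$$
Here $|v_0|\le C\kappa/r_0$ is small compared with $\zeta|W|$. So $z_0$ lies on the original graph; that is, $z_0=\tilde X^{\tau(0)}x'$ with $x'\in W$ and $|\tau(0)|\le C\kappa r_0^{-2}$. Let $\tau'=1+h$. If $C_1$ is large, $x'$ shadows $x$, even with $e_x/4$ in place of $e_x$.

\emph{Step 2: a good point has many shadows.} Apply Lemma \ref{cells} ii) to $\tilde X$ at $x'$, with depth $\tau(T)$ and with $c\zeta$ in place of $\zeta$. If $c$ is small, \eqref{slide} and \eqref{back} show that every $y$ in the resulting cell shadows $x$, with time change $\tau_y\circ\tau$. Since $\zeta\le\|W\|$, the last relation in \eqref{slide} gives
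\begin{equation}\label{many}
r_W\int_{\{y:\ y\text{ shadows }x\}}\tilde J_T(y)\,dy\ge c\zeta.
\end{equation}

\emph{Step 3: a point shadows few good points.} Suppose that $y$ shadows the good points $x$ and $\hat x$. Compose one time change with the inverse of the other, extending the latter with slope one to small negative times. This gives a continuous $\tau$ on $[0,T-1]$ with $|\tau(0)|\le Ce_x(0)$ and
$$|X^{\tau(t)}\hat x-x_t|\le Ce_x(t)r_t.$$
Here we used that $e_x$ and $e_{\hat x}$ are comparable at corresponding times. Changing $\tau(t)$ continuously by $O(e_x(t))$, we may assume $X^{\tau(t)}\hat x\in N_t$.

Let $I\subset W$ be the arc from $x$ to $\hat x$. As long as $I$ is narrow we have $\tau=\tau_{\hat x}$, by local uniqueness, and $I^t$ is almost straight. Thus $\ell_t\le Ce_x(t)\le C\delta_2$. By continuity $I$ is narrow up to time $T-1$, and it is a cell of that depth. So $r_W\int_IJ_T\le C$ by \eqref{slide}. Since $x$ and $\hat x$ were arbitrary,
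\begin{equation}\label{few}
r_W\int_{\{x\text{ good}:\ y\text{ shadows }x\}}J_T(x)\,dx\le C.
\end{equation}

Finally, integrate the hypothesis over all pairs $(x,y)$ with $x$ good and $y$ shadowing $x$. Use \eqref{many} on the left and \eqref{few} on the right.
\end{proof}

\subsubsection{The invariance principle on unstable curves}
\begin{lemma}\label{wip}
Let $W$ range over the $u$-curves with $\|W\|\ge\rho$.
\begin{enumerate}
\item[i)] Let $\varphi\in\mathcal C^\alpha$, and let $F\ge0$ be bounded and Lipschitz on $C[0,L]$. As $n\to\infty$, uniformly in $W$,
$$C_\rho^{-1}\E F(\sigma(\varphi)B)-o(1)\le\E_WF(B_n)\le C_\rho\E F(\sigma(\varphi)B)+o(1).$$
\item[ii)] Fix $\beta\in(0,1]$. As $A\to\infty$, uniformly in $W$, $T\ge1$ and $f\in\mathcal C^\beta$,
$$\PP_W\Big(\max_{t\le T}|S_t^0f-t\mu(f)|>A\|f\|_\beta\sqrt T\Big)\to0.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $s>0$ such that $X_0^s$ is ergodic for $\mu$. Since $\|B_n\circ X_0^s-B_n\|_\infty\to0$, Eagleson's theorem in the form \cite[Theorem 1]{Z} shows that the convergence in d) holds under every probability measure absolutely continuous with respect to $\mu$.

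Extend the function $\xi$ of Section \ref{known} to a flow box, constantly along orbits. By c), the integrals $S^0_tf$ at two points of the box with the same value of $\xi$ differ by at most $C_\beta\|f\|_\beta$. By a), there are a box and an open interval $I_0$ such that Lebesgue measure on $I_0$ is absolutely continuous with respect to $\xi_*\mu$. So d) holds for every absolutely continuous probability measure on $\xi^{-1}(I_0)$. Almost every orbit in $U_0$ visits this open set. Splitting according to the time of a visit, we obtain d) for every absolutely continuous probability measure $m$ on $U_0$.

Statement ii) also holds with $m$ in place of $\PP_W$. Indeed, given $p>0$, consider the sets
$$\Big\{f\in\mathcal C^\beta:\ \sup_{T\ge1}m\Big(\max_{t\le T}|S^0_tf-t\mu(f)|>j\sqrt T\Big)\le p\Big\},\qquad j\in\mathbb N.$$
They are closed, and they cover $\mathcal C^\beta$ by what we have just proved. By Baire's theorem one of them contains a ball. Taking differences gives the bound $2p$ on the unit ball, for a large enough $A$.

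On the curves under consideration $r\ge\sqrt\rho$, and the tangents are uniformly transverse to $E^s\oplus\R X_0$. So there are finitely many flow boxes such that each $W$ splits into a bounded number of arcs, each lying in a box, on which $\xi$ is uniformly bi-Lipschitz. The image of the longest arc contains one of finitely many fixed intervals. Normalised length on any of these intervals, or on the whole range of $\xi$ in a box, equals $\xi_*m$ for an absolutely continuous $m$. Comparison with these finitely many measures proves i) and ii).
\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of 1) and 2) of Theorem \ref{main}]
Assume $\mu(\varphi)=0$, and first let $X\in\mathcal X_\eps$. By Lemma \ref{cells}, $X$ has distortion at most a constant $D$ up to time $2/\eps$. Take $p,\rho$ from Proposition \ref{renewal}. We compare $X$ with $\tilde X=X_0$, so that $\kappa=\eps$. By \eqref{notgood} we can fix small constants $\zeta,c_0$ such that, for $T=c_0/\eps$ and $\|W\|\ge\rho$, the points that are not good have probability at most $p/2$.

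Let $\sigma'>\sigma(\varphi)$ and $A>0$, and put
$$H=A\sigma'\sqrt T+C_\alpha\|\varphi\|_\alpha\eps^{\alpha-1}.$$
A good point satisfies $\int_0^Tr_s^{-2}ds\le C/\eps$. So \eqref{shsum}, \eqref{shjac} and Proposition \ref{compare} give
$$\PP_W\Big(\text{good},\ \max_{t\le T}|S_t\varphi|>H\Big)\le C\,\PP_W\Big(\max_{t\le T}|S^0_t\varphi|>A\sigma'\sqrt T\Big).$$
By Lemma \ref{wip} i) we can choose $A$, independently of $\varphi$ and $\sigma'$, so that the right side is at most $p/2$ when $\eps\le\eps(\varphi,\sigma')$. Then \eqref{block} holds for both functions $f=\pm\varphi-11H/T$. Hence $\limsup_{t\to\infty}|S_t\varphi|/t\le11H/T$ almost everywhere.

Now suppose only that $\|X-X_0\|_{C^1}\le\eps$. The hyperbolic equilibria move by $O(\eps)$. Using fixed bump functions, we find a diffeomorphism $\phi$ which moves them back, is the identity outside $U$, and satisfies $\|\phi-\id\|_{C^2}\le C\eps$. As $X_0$ is $C^2$, we have $\phi_*X\in\mathcal X_{C\eps}$. The conjugacy changes the time averages of $\varphi$ by at most $C\|\varphi\|_\alpha\eps^\alpha$. Therefore, for $\eps\le\eps(\varphi,\sigma')$,
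$$\Delta(\varphi,\eps)\le C\sigma'\sqrt\eps+C_\alpha\|\varphi\|_\alpha\eps^\alpha.$$
This proves 2). Since $\Delta(\varphi,\eps)\le2\|\varphi\|_\infty$, it also shows that the continuous seminorms $\eps^{-\min\{\alpha,1/2\}}\Delta(\cdot,\eps)$, $0<\eps\le\eps_0$, are pointwise bounded on $\mathcal C^\alpha$. The uniform boundedness principle gives 1).
\end{proof}

\subsection{The lower bound}
We normalise $\varphi\in\mathcal C^\alpha$ so that $\mu(\varphi)=0$ and $\sigma(\varphi)=1$. For a large integer $n$, we shall lower the rate of expansion by about $1/n$ at points where $S_n\varphi/\sqrt n$ is large. This makes such orbits more likely.

\subsubsection{A Brownian estimate}
Let $G(z)=\max\{-K,\min\{z,K\}\}$. For an integer $L\ge2$ and a path $B\in C[0,L]$ put
$$\mathcal H(B)=\int_0^{L-1}G\big(B(u+1)-B(u)\big)\,du,\qquad \operatorname{dev}(B)=\max_{u\le L}|B(u)-u|.$$
\begin{lemma}\label{brown}
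There is an absolute constant $K$ such that, for standard Brownian motion,
$$\lim_{L\to\infty}\frac{\E[e^{\mathcal H(B)};\ \operatorname{dev}(B)>L/30]}{\E e^{\mathcal H(B)}}=0.$$
\end{lemma}
\begin{proof}
With the identity in place of $G$, the functional becomes $\mathcal H_\infty=\int_0^Lh\,dB$, where $h(u)=\min\{u,1,L-u\}$. Moreover
$$|\mathcal H-\mathcal H_\infty|\le\mathcal R:=\int_0^{L-1}\big(|B(u+1)-B(u)|-K\big)_+du.$$
Let $\mathbb Q$ be the probability measure with density proportional to $e^{\mathcal H_\infty}$. By the Cameron--Martin theorem, $B(u)-\int_0^uh$ is a Brownian motion under $\mathbb Q$. Since $|u-\int_0^uh|\le1$, for large $L$ we have
$$\mathbb Q(\operatorname{dev}(B)>L/30)\le2e^{-(L/30-1)^2/(2L)}.$$
Write $\mathcal R$ as an integral over $u\in[0,1]$ of a sum over the independent increments on the intervals $[u+j,u+j+1]$. Jensen's inequality gives $\E_{\mathbb Q}e^{2\mathcal R}\le m_K^L$, where $m_K=\E e^{2(|B(1)|+1-K)_+}$. By Cauchy--Schwarz, the ratio in the statement is at most
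$$\frac{\E_{\mathbb Q}[e^{\mathcal R};\ \operatorname{dev}(B)>L/30]}{\E_{\mathbb Q}e^{-\mathcal R}}\le\mathbb Q(\operatorname{dev}(B)>L/30)^{1/2}\,m_K^L.$$
As $m_K\to1$ when $K\to\infty$, we may choose $K$ with $m_K<e^{1/4000}$.
\end{proof}
We fix this $K$. From now on, terms $o(1)$ and $O(\cdot)$ refer to $n\to\infty$. They may depend on $\varphi$ and $L$, but are uniform in points and curves. The constants $C,c$ depend on neither $\varphi$ nor $L$.

\subsubsection{Construction of the perturbation}
Let $e^s$ be a unit vector in $E^s$, and define
$$\omega(v)=|\det(v,X_0,e^s)|,\qquad\psi=\operatorname{div}X_0-\langle DX_0e^s,e^s\rangle.$$
The function $\psi$ is $\theta$-H\"older, and Liouville's formula gives
\begin{equation}\label{liouville}
\omega(DX_0^tv)=e^{S_t^0\psi}\,\omega(v).
\end{equation}
For a vector field $X$ put $g^X=G(S_n\varphi/\sqrt n)$, where $S_n$ is computed with $X$. Let $\eta=n^{-2/\min\{\alpha,\theta\}}$.

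\begin{lemma}\label{construction}
After shrinking $U$, there is a Lipschitz function $\chi\ge0$ with $\mu(\chi)=1$ and the following property; neither $U$ nor $\chi$ depends on $\varphi$. For every large $n$ there are a field $X\in\mathcal X_{C/n}$ and a function $w$ such that
\begin{itemize}
\item $X-X_0$ is $C^\infty$ and $|X-X_0|\le C\eta r/n$;
\item $|w|\le C$, and $w$ is Lipschitz with constant $C/\eta$;
\item on every $u$-curve, for $t\le n^{5/4}$,
\begin{equation}\label{jac}
\Big|\log J_t-S_t\psi+\frac1nS_t(\chi g^X-w)\Big|\le C.
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
\emph{The cross-section.} Take $z_0\in\Lambda$ with dense forward orbit, and a small flat cross-section through $z_0$ inside $U_0$. On it we use $C^{1+\theta}$ coordinates $(\xi,\nu)$ centred at $z_0$, so that the leaves are the level sets of $\xi$. By b) there are $\nu_-<0<\nu_+$ with $(0,\nu_\pm)\notin\Lambda$. Shrink $U$ so that these two points are outside $\overline U$. Let
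$$\Sigma=\{|\xi|\le\xi_0,\ \nu_-\le\nu\le\nu_+\}.$$
For small $\xi_0$, the set $\overline U\cap\Sigma$ stays at a definite distance from the edges $\nu=\nu_\pm$. No orbit meets the leaf $\Sigma\cap\{\xi=0\}$ twice, since otherwise the orbit of $z_0$ would converge to a periodic orbit or an equilibrium. So the minimal return time to $\Sigma$ tends to infinity as $\xi_0\to0$.

We can therefore fix $\xi_0$ so that all returns to $\Sigma$ lie in $U$, and so that the following holds by c). If one of two points on the same leaf returns to $\Sigma$, then so does the other. Their first returns lie on the same leaf, and the difference of their $\nu$-coordinates is at least halved.

On the flow box $X_0^{[0,1]}(\Sigma)$ we use the coordinates $(z,s)\mapsto X_0^sz$. Choose the following smooth functions:
\begin{itemize}
\item $b(s)$ is nondecreasing, equal to $0$ near $s=0$ and to $1$ near $s=1$;
\item $\chi_1(\xi)\ge0$ is positive at $0$ and supported in $|\xi|\le\xi_0/2$;
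\item $\chi_2(\nu)\ge0$ vanishes near $\nu_\pm$ and equals $1$ near $\overline U\cap\Sigma$.
\end{itemize}
Let $\chi=\chi_1(\xi)\chi_2(\nu)b'(s)$ in the box, and $\chi=0$ outside. Since $z_0$ is in the support of $\mu$, we can scale $\chi_1$ so that $\mu(\chi)=1$.

\emph{A family of perturbations.} Let $\hat g(\xi)$ be continuous, with $|\hat g|\le K\chi_1$. Let $\bar g(\xi)$ be its mean over $[\xi-\eta,\xi+\eta]$, and put
$$k(\xi)=-\frac1n\int_{-\infty}^\xi(\hat g-\bar g),\qquad \Theta(\xi,\nu)=(\xi+\chi_2(\nu)k(\xi),\nu),$$
and $w=\bar g(\xi)\chi_2(\nu)b'(s)$. Then $w$ has the stated bounds. The function $k$ is supported in $|\xi|\le\xi_0/2+\eta$, and $|k|\le C\eta/n$, $|k'|\le C/n$. So, in the flat coordinates of $\Sigma$,
$$|\Theta-\id|\le C\eta/n,\qquad\|D\Theta-\id\|\le C/n+C(\eta/n)^\theta\le C/n.$$
In these flat coordinates let $\Theta_s=\id+b(s)(\Theta-\id)$. Define $X=X_0$ outside the box, and inside it
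$$X=\partial_s+b'(s)\,(\Theta-\id)\circ\Theta_s^{-1}.$$
This field is $C^1$ and satisfies the stated bounds. The orbit that enters the box at $(z,0)$ is $(\Theta_sz,s)$, and it leaves at $(\Theta z,1)$.

On $U\cap\Sigma$ the map $\Theta$ sends leaves to leaves and preserves $\nu$. So the $X$-orbits of two points $z,z'\in U\cap\Sigma$ on the same leaf are on a common leaf at each return, and their distance at the $j$-th return is at most $C2^{-j}$. After that return they converge exponentially until the next one, up to a time shift of at most $C2^{-j}$. Summing over $j$,
\begin{equation}\label{leaf}
|S_t\varphi(z)-S_t\varphi(z')|\le C_\alpha\|\varphi\|_\alpha\qquad(t\ge0).
\end{equation}

\emph{The choice of $\hat g$.} Consider the map that sends $\hat g$ to the function $\xi\mapsto\chi_1(\xi)g^X(\xi,0)$, where $X$ is built from $\hat g$. It is a continuous map of the closed convex set $\{|\hat g|\le K\chi_1\}$ into itself. Its image is equicontinuous, because $n$ is fixed and the fields are uniformly Lipschitz. By Schauder's theorem it has a fixed point, and we use this $\hat g$.

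Consider a crossing of the box that starts at $(\xi,\nu)\in U\cap\Sigma$. Along it $g^X=g^X(\xi,0)+O(n^{-1/2})$ by \eqref{leaf}, and the position in $\Sigma$ changes by at most $C\eta/n$. So the integral of $\chi g^X-w$ along the crossing is
$$\hat g(\xi)-\bar g(\xi)+O(n^{-1/2}).$$
On $T\Sigma$, $\omega$ equals $|d\xi|$ times a positive $\theta$-H\"older function. By \eqref{liouville}, the increment of $\log\omega$ along the crossing is therefore the integral of $\psi$ plus
$$\log(1+k'(\xi))+O(\eta^\theta)=-\frac1n\big(\hat g(\xi)-\bar g(\xi)\big)+O(n^{-2}).$$
Between crossings \eqref{liouville} holds exactly. If $v$ is tangent to a $u$-curve at $x$ and $x_t$ is outside the box, then
$$\omega(DX^tv)\asymp|DX^tv\wedge X(x_t)|=J_t(x)\,|v\wedge X(x)|.$$
There are at most $t$ complete crossings, each with error $O(n^{-3/2})$, and the incomplete ones contribute at most $C$. This proves \eqref{jac}.

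Finally replace $X-X_0$ by a mollification, keeping $w$. If the mollification is close enough in $C^1$, then \eqref{jac} persists, because it concerns a bounded time interval. The other bounds also persist.
\end{proof}

\subsubsection{The statistics of the perturbed flow}
\begin{proof}[Proof of 3) of Theorem \ref{main}]
Let $X$ be given by Lemma \ref{construction}, and let $T=Ln$. Choose $\beta$ so that $\eta^{-\beta}=n^{1/4}$. Then $\beta$ does not depend on $n$, and $\|w\|_\beta\le Cn^{1/4}$.

\emph{Step 1: distortion.} Consider two orbits, each of $X$ or of $X_0$, and let $t\le2T$. Suppose that their integrals of $\varphi$ and of $\chi$ over $[0,s]$ differ by $O(1)$ for all $s\le t$. Let $g$ stand for $g^X$ or $g^{X_0}$, as appropriate. We claim that
\begin{equation}\label{tilt}
\text{their integrals of $n^{-1}\chi g$ over $[0,t]$ differ by at most $C+o(1)$.}
\end{equation}
The last $n$ units of time contribute at most $C$. Before that, the values of $g$ on the two orbits differ by $O(n^{-1/2})$, and they are $O(n^{-1/2})$-Lipschitz in time. Integration by parts now proves \eqref{tilt}.

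By \eqref{jac}, \eqref{tilt} and Lemma \ref{cells} i), for large $n$ the field $X$ has distortion at most $D$ up to time $2T$, where $D$ depends on neither $L$ nor $\varphi$. The same holds for $X_0$, by Lemma \ref{cells} with $\eps=0$. Take $p,\rho$ from Proposition \ref{renewal}, and let $\|W\|\ge\rho$.

\emph{Step 2: the ratio of the Jacobians.} Let $J^0_t$ be the Jacobian of $X_0$. For $y\in W$ put
$$Z(y)=n^{-1}S_T^0(\chi g^{X_0}-w)(y).$$
Note that $|Z|\le CL$. Call an orbit \emph{regular} if $\int_0^Tr_t^{-2}dt\le n\log n$. By Lemma \ref{growth}, this has probability $1-o(1)$ for either flow.

We use Proposition \ref{compare} for $X$ and $X_0$ in both orders, with $\kappa=C\eta/n$. Consider an $X$-orbit starting at $x$ and an $X_0$-orbit starting at $y$. Suppose that one of them is good and regular, and is shadowed by the other. By \eqref{shsum}, their integrals of $\varphi$ and $\chi$ differ by $O(1)$, and those of $\psi$ by at most $C$. Those of $w$ differ by $O(n^{1/4}+n^{1-\beta}\log n)=o(n)$. Write $B^X_n(u)=S_{nu}\varphi/\sqrt n$. By \eqref{jac} and \eqref{tilt},
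\begin{equation}\label{ratio}
\frac{J^0_T(y)}{J_T(x)}\asymp e^{Z(y)},\qquad\|B^X_n(x)-B_n(y)\|_\infty=o(1).
\end{equation}

We next identify $Z$. By Lemma \ref{wip} ii), $n^{-1}S_T^0w-L\mu(w)\to0$ in probability. Likewise the uniformly Lipschitz functions $\Xi_n(u)=n^{-1}S^0_{nu}\chi$ converge uniformly to $u$, in probability. Moreover,
$$n^{-1}S^0_{T-n}(\chi g^{X_0})=\int_0^{L-1}G\big(B_n(u+1)-B_n(u)\big)\,d\Xi_n(u).$$
Lemma \ref{wip} i), applied to a truncated modulus of continuity, shows that the integrand is equicontinuous in probability. So the integral is $\mathcal H(B_n)+o(1)$ in probability. Hence, outside a set of probability $o(1)$,
\begin{equation}\label{Z}
|Z-\mathcal H(B_n)+L\mu(w)|\le C.
\end{equation}

\emph{Step 3: a lower bound for $\mu(w)$.} In this step cells, good points and $Q_t$ refer to $X_0$. Apply Proposition \ref{compare} with $X_0$ as the first field. Take $F=e^Z$ on regular orbits, $F=0$ elsewhere, and $\tilde F=C$. By \eqref{ratio} and \eqref{Z},
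\begin{equation}\label{mass}
\E_W[e^{\mathcal H(B_n)};\text{ good}]\le C\zeta^{-1}e^{L\mu(w)}+o(1).
\end{equation}

To remove the restriction to good points, cover $W$ by standard cells $I$ of depth $t=T-n^{1/4}$. On each of them $\mathcal H(B_n)$ varies by $o(1)$. By \eqref{standard} and Lemma \ref{growth} applied to $I^t$, the mean of $Q_T$ over $I$ is at most $C(1+e^{-\gamma(T-t)}\min_IQ_t)$. Since $\E_WQ_t\le C$, it follows that
$$\E_W[e^{\mathcal H(B_n)}Q_T]\le C\,\E_We^{\mathcal H(B_n)}+o(1).$$
For small $\zeta$ and large $n$, a point of the middle half of $W$ with regular orbit is good unless $Q_T\ge c/\zeta$. Apply Lemma \ref{wip} i) to $W$ and to its middle half. We find that the left side of \eqref{mass} is at least $(c-C\zeta)\E e^{\mathcal H(B)}-o(1)$. Thus, if $\zeta$ is below a constant independent of $L$, then for large $n$
\begin{equation}\label{muw}
e^{L\mu(w)}\ge c\,\zeta\,\E e^{\mathcal H(B)}.
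\end{equation}

\emph{Step 4: conclusion.} Now apply Proposition \ref{compare} with $X$ as the first field. Let $F$ be the indicator function of the regular orbits with $\operatorname{dev}(B_n^X)>L/20$. By \eqref{ratio} we can take $\tilde F=Ce^Z\mathbf 1\{\operatorname{dev}(B_n)>L/25\}$. Use \eqref{notgood}, \eqref{Z}, Lemma \ref{wip} i) with a Lipschitz cut-off, and \eqref{muw}. This gives
$$\PP_W\Big(\operatorname{dev}(B_n^X)>\frac L{20}\Big)\le C\zeta+\frac C{\zeta^2}\,\frac{\E[e^{\mathcal H(B)};\ \operatorname{dev}(B)>L/30]}{\E e^{\mathcal H(B)}}+o(1).$$
Choose $\zeta$ small, then $L$ large by Lemma \ref{brown}, and then $n$ large. The right side becomes smaller than $p$.

Let $f=1/(4\sqrt n)-\varphi$ and $H=L\sqrt n/20$. If $\operatorname{dev}(B_n^X)\le L/20$, then
$$S_{nu}f\le\sqrt n\,\Big(\frac L{20}-\frac{3u}4\Big)\qquad(0\le u\le L).$$
So $S_tf\le H$ on $[0,T]$ and $S_Tf\le-14H$. Thus \eqref{block} holds, and Proposition \ref{renewal} gives
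$$\liminf_{t\to\infty}\frac1tS_t\varphi\ge\frac1{4\sqrt n}$$
almost everywhere. Since $\|X-X_0\|_{C^1}\le C/n$, it remains to take $n=\lceil C/\eps\rceil$.
\end{proof}

\subsubsection{Optimality of the exponent}
\begin{proof}[Proof of 4) of Theorem \ref{main}]
For $\alpha\ge1/2$ this follows from 3) and d). Let $\alpha<1/2$, and suppose that 1) holds with an exponent $\alpha'>\alpha$. Applying it to the translated fields $X_0(\cdot-h)$ gives, for small $h\in\R^3$,
$$|\mu(\varphi(\cdot+h))-\mu(\varphi)|\le C_\alpha\|\varphi\|_\alpha|h|^{\alpha'}.$$
Let $\varrho_j$ be an even mollifier at scale $2^{-j}$, and let $\mu_j=\mu*\varrho_j*\varrho_j$. If $|f|\le1$, then $\varphi=f*(\varrho_j+\varrho_{j+1})$ satisfies $\|\varphi\|_\alpha\le C2^{j\alpha}$. Hence
$$|\mu_j(f)-\mu_{j+1}(f)|=|\mu(\varphi*\varrho_j)-\mu(\varphi*\varrho_{j+1})|\le C_\alpha2^{-j(\alpha'-\alpha)}.$$
So the densities of $\mu_j$ converge in $L^1$, and $\mu$ is absolutely continuous. This contradicts b).
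\end{proof}

\end{document}
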